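\documentclass{amsart}

\usepackage{amsthm,amsmath,amssymb,amsfonts}
\usepackage[colorlinks, linkcolor=blue, citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\rank}{\operatorname{rank}}

\title[The Amrutam--Hartman conjecture]{The Amrutam--Hartman conjecture for all irreducible higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a product of non-compact center-free simple groups over local fields, of total rank at least two, with minimal parabolic subgroup $P$, and let $\Gamma<G$ be an irreducible lattice. We prove that the $\Gamma$-invariant von Neumann subalgebras of $L^\infty(G/P)\rtimes\Gamma$ are exactly the crossed products $L^\infty(G/Q)\rtimes\Lambda$ with $P\leq Q\leq G$ and $\Lambda\lhd\Gamma$. This settles a conjecture of Amrutam and Hartman, and extends it to groups with rank one factors and to arbitrary local fields. The assumption on the total rank cannot be removed, even for subalgebras with scalar expectation.
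\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For $1\leq i\leq d$, let $\K_i$ be a local field of any characteristic, and let $\mathbf G_i$ be a connected, simply connected, absolutely almost simple, isotropic $\K_i$-group. Denote by $G_i$ the quotient of $\mathbf G_i(\K_i)$ by its finite center. Throughout the paper we assume that
$$
 G=\prod_{i=1}^dG_i,\qquad \sum_{i=1}^d\rank_{\K_i}(\mathbf G_i)\geq2,
$$
and that $\Gamma<G$ is a lattice which is irreducible, in the sense that each $\Gamma G_i$ is dense in $G$. This covers all irreducible lattices in connected semisimple real Lie groups with trivial center, no compact factors and real rank at least two. Examples are $\mathrm{PSL}_n(\mathbb Z)$ for $n\geq3$, $\mathrm{PSL}_2(\mathbb Z[\sqrt2])$ and $\mathrm{PSL}_2(\mathbb Z[1/p])$.

Fix a minimal parabolic subgroup $P<G$. Homogeneous spaces of $G$ carry their invariant measure class. We consider the noncommutative Poisson boundary $L^\infty(G/P)\rtimes\Gamma$, with canonical unitaries $u_\gamma$ and canonical conditional expectation $E$ onto $L^\infty(G/P)$. A unital von Neumann subalgebra $M$ is \emph{$\Gamma$-invariant} if it is normalized by every $u_\gamma$.

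Several families of invariant subalgebras have been classified. Those contained in $L^\infty(G/P)$ are the algebras $L^\infty(G/Q)$, by the factor theorem of Margulis \cite[Theorem IV.2.11]{Mar91}. Those containing $L(\Gamma)$ are the algebras $L^\infty(G/Q)\rtimes\Gamma$, by a theorem of Boutonnet--Houdayer \cite{BH23}.

More is known when $G$ is a real Lie group and \emph{every} simple factor has rank at least two, since the noncommutative Nevo--Zimmer theorem \cite{BH21} then applies. In that setting, Kalantar--Panagopoulos \cite{KP23} showed that the invariant subalgebras of $L(\Gamma)$ come from normal subgroups. Amrutam--Hartman \cite{AH24} proved that $E(M)\subset M$ and described the invariant algebras between $L^\infty(G/Q)$ and $L^\infty(G/Q)\rtimes\Gamma$. They conjectured that the algebras $L^\infty(G/Q)\rtimes\Lambda$ exhaust all invariant subalgebras.

The closest earlier result is due to Zhou \cite[Theorem A]{Zho26}. In the same setting, it confirms the conjecture for those $M$ which meet $L^\infty(G/P)$ or $L(\Gamma)$ non-trivially, and it leaves open the case where both intersections are scalar. Analogous questions for trace-preserving actions are studied in \cite{ADJS26}.

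We prove the conjecture in full, with no condition on the ranks of the individual factors.

\begin{letterthm}\label{thmA}
Let $G$, $\Gamma$ and $P$ be as above. For every $\Gamma$-invariant von Neumann subalgebra $M\subset L^\infty(G/P)\rtimes\Gamma$, there are a parabolic subgroup $P\leq Q\leq G$ and a normal subgroup $\Lambda\lhd\Gamma$ with
$$
 M=L^\infty(G/Q)\rtimes\Lambda.
$$
\end{letterthm}

The main step is to locate all the Fourier coefficients of $M$.

\begin{letterthm}\label{thmB}
For every $\Gamma$-invariant von Neumann subalgebra $M\subset L^\infty(G/P)\rtimes\Gamma$, there is a parabolic subgroup $P\leq Q\leq G$ such that
$$
 E(M)=L^\infty(G/Q)\subset M\subset L^\infty(G/Q)\rtimes\Gamma.
$$
\end{letterthm}

The proof uses neither the noncommutative Nevo--Zimmer theorem nor the normal subgroup theorem. We borrow from Margulis' proof of the factor theorem the idea of approximating, by elements of $\Gamma$, a contraction of $G/P$ onto the rank one boundary $P_\alpha/P$ attached to a simple root $\alpha$. This already gives $E(M)=L^\infty(G/Q)\subset M$.

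The new argument concerns the second inclusion. Let $P_\alpha\leq Q$ and $s\in\Gamma$. Along the fibres of $G/P\to G/P_\alpha$, the oscillation of the $s$-th Fourier coefficients of \emph{all} contractions of $M$ is dominated by the oscillation of a single Hilbert space valued function. We apply this bound to the elements
$$
 (u_{s\gamma}b^*u_{s\gamma}^*)\,c\,(u_\gamma bu_\gamma^*)\in M\qquad(b,c\in M,\ \gamma\in\Gamma)
$$
and let $\gamma$ approach the contraction. The result is an inequality for the values of the $s$-th coefficient of $c$ on the translates of a countable configuration in $P_\alpha/P$. Rank one dynamics collapses this configuration to two points, and the inequality then says that the coefficient is constant along the fibres.

After Theorem~\ref{thmB}, we distinguish the same two cases as \cite{Zho26}. The first one contains the case left open there.

\begin{letterthm}\label{thmC}
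If $M$ is $\Gamma$-invariant and $E(M)=\C1$, then $M=L(\Lambda)$ for some $\Lambda\lhd\Gamma$.
\end{letterthm}

\begin{letterthm}\label{thmD}
If $M$ is $\Gamma$-invariant and $E(M)=L^\infty(G/Q)$ with $Q\neq G$, then $M=L^\infty(G/Q)\rtimes\Lambda$ for some $\Lambda\lhd\Gamma$.
\end{letterthm}

For real Lie groups without rank one factors, Theorem~\ref{thmC} follows from Theorem~\ref{thmB} and \cite{KP23}, and Theorem~\ref{thmD} is proved in \cite{Zho26}. We give direct proofs which cover the general case. Like that of Theorem~\ref{thmB}, they rest on the fact that $u_s^*M$ is an $M$-bimodule. In the tracial setting this fact underlies the familiar relation $u_s^*E_M(u_s)\in M'$; see \cite{CD20,KP23}.

Finally, Proposition~\ref{prop:rankone} shows that for a lattice in $\mathrm{PSL}_2(\R)$, an invariant subalgebra with $E(M)=\C1$ need not even be contained in $L(\Gamma)$.

\section{Preliminaries}

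Write $B=G/P$, $A=L^\infty(B)$ and $\cB=A\rtimes\Gamma$. Fix a quasi-invariant probability measure $\nu$ on $B$ and a probability measure $m$ on $G$ equivalent to Haar measure. A Borel subset of $B$ is null if and only if its preimage in $G$ is null. Put $\sigma_g(f)=f\circ g^{-1}$ for $f\in A$, $g\in G$, and $\sigma_\gamma(z)=u_\gamma zu_\gamma^*$ for $z\in\cB$, $\gamma\in\Gamma$.

\subsection{Fourier coefficients.}
For $z\in\cB$ and $t\in\Gamma$, let $z_t=E(u_t^*z)$. We choose Borel representatives so that $\widehat z(x)=(z_t(x))_{t\in\Gamma}$ defines a Borel map $\widehat z:B\to\ell^2(\Gamma)$ bounded by $\|z\|$. For $b,z\in\cB$, $f\in A$ and $\gamma\in\Gamma$, we have almost everywhere
\begin{align}
 E(b^*z)(x)&=\langle\widehat z(x),\widehat b(x)\rangle,\label{eq:parseval}\\
 E(b^*fb)(x)&=\sum_{t\in\Gamma}|b_t(x)|^2f(tx),\label{eq:markov}\\
 (\sigma_\gamma^{-1}(z))_t(x)&=z_{\gamma t\gamma^{-1}}(\gamma x).\label{eq:conj}
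\end{align}
A bounded sequence in $\cB$ converges ultraweakly to $z$ as soon as its Fourier coefficients converge ultraweakly to those of $z$, since $z$ is then its only cluster point.

Let $D\subset A$ be a $\Gamma$-invariant von Neumann subalgebra and $\Lambda\leq\Gamma$ a subgroup. Then
\begin{equation}\label{eq:membership}
 D\rtimes\Lambda=\{z\in\cB\mid z_t\in D\text{ for all }t,\ z_t=0\text{ for }t\notin\Lambda\}.
\end{equation}
Indeed, by the commutation theorem \cite[\S X.1]{Tak03}, $A\rtimes\Gamma$ and $D\rtimes\Gamma$ are the fixed point algebras of $\sigma\otimes\operatorname{Ad}\rho$ in $A\,\overline\otimes\,\mathbb B(\ell^2\Gamma)$ and $D\,\overline\otimes\,\mathbb B(\ell^2\Gamma)$, where $\rho$ is the right regular representation. The matrix entries of $z$ are $\Gamma$-translates of the $z_t$, which gives \eqref{eq:membership} for $\Lambda=\Gamma$. For general $\Lambda$, apply the canonical expectation $D\rtimes\Gamma\to D\rtimes\Lambda$.

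\subsection{Semisimple groups.}
Let $S\subset P$ be the image of a product of maximal split tori, and let $\Delta$ be the disjoint union of the corresponding sets of simple roots. Our rank assumption reads $|\Delta|\geq2$. We use the following standard facts; see \cite{BT65}, \cite[Chapters I and II]{Mar91} and, for (F3), \cite[Appendix B]{Zim84}.

\begin{itemize}
\item[(F1)] Each $G_i$ is non-abelian and simple as an abstract group. Give it the quotient of the Zariski topology of $\mathbf G_i(\K_i)$. Proper Zariski closed subsets of $G_i$ are Haar null. The projection of $\Gamma$ to $G_i$ is Zariski dense, by irreducibility if $d\geq2$ and by the Borel--Wang density theorem if $d=1$.
\item[(F2)] The subgroups $Q$ containing $P$ are the standard parabolic subgroups $Q=\prod_iQ_i$. Each $\alpha\in\Delta$ gives such a subgroup $P_\alpha=P\sqcup Uw_\alpha P$, where $U$ is the unipotent radical of $P$ and $w_\alpha$ normalizes $S$. Every $Q$ is generated by $P$ and the $P_\alpha$ that it contains. Hence, inside $A$,
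$$
 L^\infty(G/Q)=\bigcap_{P_\alpha\leq Q}L^\infty(G/P_\alpha).
$$
\item[(F3)] The $G$-invariant von Neumann subalgebras of $A$ are the algebras $L^\infty(G/Q)$ with $P\leq Q\leq G$.
\item[(F4)] The right action of $G$ on $\Gamma\backslash G$ is mixing. This is the Howe--Moore theorem \cite{HM79}, which applies because each $G_i$ acts ergodically by irreducibility.
\end{itemize}

We shall also use an elementary remark.
\begin{itemize}
\item[(F5)] In a non-abelian simple group, a conjugacy class $C\neq\{e\}$ is not contained in a left coset of a proper subgroup.
\end{itemize}
Indeed, that subgroup would contain the non-trivial normal subgroup generated by $C^{-1}C$.

The next lemma is a slight strengthening of the well-known essential freeness of $\Gamma\curvearrowright G/Q$; compare \cite[Lemma 6.2]{BH21}.

\begin{lemma}\label{lem:free}
Each projection $\Gamma\to G_i$ is injective. If $P\leq Q\lneq G$, $r\in G$ and $\gamma\in\Gamma\setminus\{e\}$, then $k^{-1}\gamma k\notin rQ$ for almost every $k\in G$. In particular,
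\begin{equation}\label{eq:commutant}
 L^\infty(G/Q)'\cap\cB=A.
\end{equation}
\end{lemma}

\begin{proof}
The kernel of $\Gamma\to G_i$ is discrete and normalized by the dense subgroup $\Gamma G_i$. It is thus a discrete normal subgroup of $G$, hence trivial by (F1). Now choose $i$ with $Q_i\neq G_i$. Since $\gamma_i\neq e$, the Zariski closed set $\{k\in G_i\mid k^{-1}\gamma_ik\in r_iQ_i\}$ is proper by (F5), and therefore null.

For $r=e$, this says that $\Gamma$ acts essentially freely on $G/Q$. If $z\in\cB$ commutes with $f\in A$, then $(f(tx)-f(x))z_t(x)=0$ almost everywhere. Letting $f$ run through a countable family separating the points of $G/Q$ gives \eqref{eq:commutant}.
\end{proof}

\subsection{Contraction onto a rank one boundary.}\label{sub:contraction}
Fix $\alpha\in\Delta$, and put $w=w_\alpha$ and $Y=P_\alpha/P\subset B$. Let $V^-$ be the unipotent radical of the parabolic subgroup opposite to $P_\alpha$. The map $(v,y)\mapsto vy$ is a homeomorphism from $V^-\times Y$ onto an open conull set $\Omega\subset B$. Define
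$$
 \theta:\Omega\to Y,\qquad\theta(vy)=y,
$$
and extend $\theta$ by a constant outside $\Omega$. If $\alpha$ is a root of $\mathbf G_i$, then $\theta|_\Omega$ depends only on the $i$-th coordinate, and is given by an algebraic morphism on a Zariski open subset of the flag variety of $\mathbf G_i$.

In each factor, take a cocharacter of the split torus which is orthogonal to $\alpha$ and positive on all other simple roots, and evaluate it at a scalar of absolute value greater than one. This gives an element $a\in S$ which centralizes the Levi factor of $P_\alpha$, and hence fixes $Y$ pointwise. It satisfies $a^nva^{-n}\to e$ for $v\in V^-$. Together with the description of a parabolic subgroup by a cocharacter, this yields, as $n\to+\infty$,
\begin{equation}\label{eq:a}
 a^nx\to\theta(x)\quad(x\in\Omega),\qquad\quad a^{-n}ga^n\to\infty\quad(g\in G\setminus P_\alpha).
\end{equation}
Since $|\Delta|\geq2$, we have $P_\alpha\neq G$ and $a^n\to\infty$. This is our only use of the rank assumption.

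For a Borel map $F$ from $B$ to a separable Hilbert space, put
$$
 \partial F(k)=F(kP)-F(kwP),\qquad F^{h,g}(x)=F(h\theta(gx))\qquad(g,h,k\in G,\ x\in B).
$$
On scalar functions, $\partial$ induces an ultraweakly continuous linear map $A\to L^\infty(G)$ which vanishes on $L^\infty(G/P_\alpha)$.

\begin{lemma}\label{lem:geometry}
The following statements hold.
\begin{enumerate}
\item If $F:B\to\cH$ is a bounded Borel map into a separable Hilbert space and $x_n\to x$ in $B$, then $\int_G\|F(hx_n)-F(hx)\|\,dm(h)\to0$.
\item Let $f$ be a bounded Borel function on $B$, and let $y\neq y'$ in $Y$. If $f(hy)=f(hy')$ for almost every $h\in G$, then $f\in L^\infty(G/P_\alpha)$.
\item For each $y\in Y$, there are $y_\infty\in Y\setminus\{y\}$ and $l_n\in P_\alpha$ such that $l_ny=y$ and $l_ny'\to y_\infty$ for all $y'\in Y\setminus\{y\}$.
\item Let $t_0\in\Gamma$. For almost every $(g,k)\in G\times G$, the point $\theta(gt_0kP)$ differs from $\theta(gtkP)$ for all $t\in\Gamma\setminus\{t_0\}$, and from $\theta(gtkwP)$ for all $t\in\Gamma$.
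\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $x_n=g_nP$ and $x=gP$ with $g_n\to g$, and use the continuity of right translations in $L^1_{\rm loc}(G;\cH)$.

(2) Write $y=lP$ and $y'=l'P$. The class of $k\mapsto f(kP)$ in $L^\infty(G)$ is right invariant under $P$ and under $l^{-1}l'\in P_\alpha\setminus P$. These generate $P_\alpha$ by (F2).

(3) By transitivity we may assume $y=eP$. Choose $l\in S$ with $l^nul^{-n}\to e$ for all $u\in U$. It fixes $eP$ and $wP$. Every point of $Y\setminus\{eP\}$ has the form $uwP$ with $u\in U$, and $l^nuwP=l^nul^{-n}wP\to wP$.

(4) For $r\in G$, let $Z_r=\{g\in G\mid\theta(grP)=\theta(gP)\}$. Up to a null set, $Z_r$ is defined by a Zariski closed condition on one coordinate of $g$. Hence it is null or conull. The set $R$ of those $r$ for which $Z_r$ is conull is a subgroup containing $P$. As $\theta$ is continuous on $\Omega$ and fixes the two distinct points $eP,wP\in\Omega$, the set $Z_w$ misses a neighborhood of $e$. So $w\notin R$, and $R$ is a proper parabolic subgroup. By construction,
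$$
 r^{-1}r'\notin R\quad\Longrightarrow\quad\theta(grP)\neq\theta(gr'P)\ \text{ for almost every }g.
$$
Take $r'=t_0k$, and $r=tk$ or $r=tkw$. For $t\neq t_0$, Lemma~\ref{lem:free} gives $k^{-1}t^{-1}t_0k\notin R\cup wR$ for almost every $k$, so that $r^{-1}r'\notin R$ in both cases. For $r=t_0kw$, we have $r^{-1}r'=w^{-1}\notin R$. We conclude by Fubini's theorem and the countability of $\Gamma$.
\end{proof}

The following lemma adapts the approximation step in Margulis' factor theorem (\cite[\S IV.2]{Mar91}, \cite[Chapter 8]{Zim84}) to the crossed product.

\begin{lemma}\label{lem:approx}
Let $z\in\cB$, let $f=z_e$, and let $\xi:B\to\ell^2(\N)$ be a bounded Borel map. For almost every $h\in G$ and every $g\in G$, there is a sequence $(\gamma_j)$ in $\Gamma$ such that
$$
 \sigma_{\gamma_j}^{-1}(z)\to f^{h,g}\ \text{ ultraweakly},\qquad
 \xi\circ\gamma_j\to\xi^{h,g}\ \text{ almost everywhere}.
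$$
\end{lemma}

\begin{proof}
Let $F=(\widehat z,\xi):B\to\cH=\ell^2(\Gamma)\oplus\ell^2(\N)$. By \eqref{eq:a}, Lemma~\ref{lem:geometry}(1) and dominated convergence,
$$
 \int_G\int_B\|F(ha^nx)-F(h\theta(x))\|\,d\nu(x)\,dm(h)\to0.
$$
So there is a sequence $n_j\to\infty$ such that almost every $h$ satisfies
\begin{itemize}
\item[(i)] $F\circ(ha^{n_j})\to F^{h,e}$ in $L^1(B,\nu;\cH)$.
\end{itemize}
Let $O\subset\Gamma\backslash G$ be non-empty and open, let $J\in\N$, and let $X$ be the set of points $\omega\in\Gamma\backslash G$ with $\omega a^{n_j}\notin O$ for all $j\geq J$. Then $Xa^{n_j}\cap O=\emptyset$ for $j\geq J$, so $X$ is null by (F4). Using a countable base of the topology, and then Lemma~\ref{lem:free}, we see that almost every $h$ also satisfies
\begin{itemize}
\item[(ii)] every tail of the sequence $(\Gamma ha^{n_j})_j$ is dense in $\Gamma\backslash G$;
\item[(iii)] $h^{-1}rh\notin P_\alpha$ for all $r\in\Gamma\setminus\{e\}$.
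\end{itemize}

Fix such an $h$, and let $g\in G$. By (ii), after passing to a subsequence we have $\Gamma ha^{n_j}\to\Gamma g^{-1}$. Thus there are $g_j\to g$ with
$$
 \gamma_j:=ha^{n_j}g_j\in\Gamma.
$$
Since $g_j\nu\to g\nu$ in norm and $F^{h,e}\circ g_j\to F^{h,g}$ in $L^1$, (i) and the boundedness of $F$ give $F\circ\gamma_j\to F^{h,g}$ in $L^1$. Along a further subsequence the convergence holds almost everywhere. This proves the assertion about $\xi$.

Let $t\in\Gamma\setminus\{e\}$. We claim that $\gamma_jt\gamma_j^{-1}$ leaves every finite subset of $\Gamma$. Otherwise it equals some $r\neq e$ for infinitely many $j$. For these $j$, the elements
$$
 a^{-n_j}(h^{-1}rh)a^{n_j}=g_jtg_j^{-1}
$$
stay bounded, contradicting (iii) and \eqref{eq:a}.

For almost every $x$, the vectors $\widehat z(\gamma_jx)$ converge in the norm of $\ell^2(\Gamma)$. Hence $z_{\gamma_jt\gamma_j^{-1}}(\gamma_jx)\to0$ for $t\neq e$, while $z_e(\gamma_jx)\to f^{h,g}(x)$. By \eqref{eq:conj}, the Fourier coefficients of $\sigma_{\gamma_j}^{-1}(z)$ converge boundedly almost everywhere to those of $f^{h,g}$.
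\end{proof}

\section{The Fourier coefficients of $M$}

From now on, $M\subset\cB$ is a $\Gamma$-invariant von Neumann subalgebra. We begin with the coefficient at the identity. For real Lie groups without rank one factors, the next statement is \cite[Lemma 5.5]{AH24}.

\begin{proposition}\label{prop:E}
There is a parabolic subgroup $P\leq Q\leq G$ such that
$$E(M)=M\cap A=L^\infty(G/Q).$$
\end{proposition}

\begin{proof}
The von Neumann algebra $D=\bigcap_{g\in G}\sigma_g(M\cap A)$ is $G$-invariant, so $D=L^\infty(G/Q)$ for some $Q$ by (F3). As $D\subset M\cap A\subset E(M)$, it suffices to prove $E(M)\subset D$.

Let $z\in M$ and $f=z_e$. Take $\alpha$ with $P_\alpha\leq Q$, and use the notation of \S\ref{sub:contraction}. By Lemma~\ref{lem:approx}, for almost every $h$ we have $f^{h,e}\circ g=f^{h,g}\in M$ for all $g\in G$. Hence $f^{h,e}\in D\subset L^\infty(G/P_\alpha)$, and $\partial f^{h,e}=0$. By Fubini's theorem, for almost every $k$,
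$$
 f(h\theta(kP))=f(h\theta(kwP))\quad\text{for almost every }h.
$$
Choose such a $k$ close enough to $e$ that $\theta(kP)\neq\theta(kwP)$. Lemma~\ref{lem:geometry}(2) gives $f\in L^\infty(G/P_\alpha)$. Since $\alpha$ was arbitrary, $f\in D$ by (F2).
\end{proof}

We turn to the other coefficients. In the next two statements, $\alpha\in\Delta$ is fixed and the notation is that of \S\ref{sub:contraction}. When $E(M)=\C1$, the map $\xi$ below is essentially $x\mapsto T_x^*\delta_s$, where $T_x$ is the field of isometries considered in \cite[Section 2]{Zho26}.

\begin{lemma}\label{lem:xi}
Assume that $E(M)\subset L^\infty(G/P_\alpha)$, and let $s\in\Gamma$. There is a bounded Borel map $\xi:B\to\ell^2(\N)$ such that every $c\in M$ with $\|c\|\leq1$ satisfies
\begin{equation}\label{eq:xi}
 |\partial c_s(k)|\leq\|\partial\xi(k)\|\quad\text{for almost every }k\in G.
\end{equation}
\end{lemma}

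\begin{proof}
Let $(c^{(n)})$ be an ultraweakly dense sequence in the unit ball of $M$, and put $\eta_n=\widehat{c^{(n)}}$. For each $x\in B$, apply the Gram--Schmidt procedure to $(\eta_n(x))_n$, recording the zero vector whenever a term lies in the span of its predecessors. We obtain Borel maps $e_l:B\to\ell^2(\Gamma)$, whose non-zero values at each point are orthonormal, and expansions
$$
 \eta_n(x)=\sum_{l\leq n}\lambda_{nl}(x)e_l(x),\qquad
 \lambda_{nl}(x)=\langle\eta_n(x),e_l(x)\rangle,\qquad
 \sum_l|\lambda_{nl}(x)|^2\leq1.
$$
The numbers $\lambda_{nl}(x)$ depend only on the Gram matrix of $(\eta_n(x))_n$. By \eqref{eq:parseval}, the entries of this matrix belong to $E(M)\subset L^\infty(G/P_\alpha)$. Hence $\lambda_{nl}(kP)=\lambda_{nl}(kwP)$ for almost every $k$.

Put $\xi(x)=(\langle e_l(x),\delta_s\rangle)_l$. Bessel's inequality gives $\|\xi(x)\|\leq1$. For almost every $k$,
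$$
 \partial c^{(n)}_s(k)=\sum_{l\leq n}\lambda_{nl}(kP)\,(\partial\xi(k))_l .
$$
So each $c^{(n)}$ satisfies \eqref{eq:xi}, by the Cauchy--Schwarz inequality. The set of $c$ satisfying \eqref{eq:xi} is ultraweakly closed, which proves the lemma.
\end{proof}

\begin{proposition}\label{prop:key}
If $E(M)\subset L^\infty(G/P_\alpha)$, then $c_s\in L^\infty(G/P_\alpha)$ for all $c\in M$ and $s\in\Gamma$.
\end{proposition}

\begin{proof}
This is clear if $M\subset A$. Otherwise, fix $b\in M$ and $t_0\in\Gamma\setminus\{e\}$ with $\|b\|\leq1$ and $b_{t_0}\neq0$. Let $s\in\Gamma$ and $c\in M$ with $\|c\|\leq1$. Put $z=u_s^*c$ and $f=z_e=c_s$, and take $\xi$ from Lemma~\ref{lem:xi}.

\smallskip
\emph{Step 1: an inequality for each element of $\Gamma$.}
For $\gamma\in\Gamma$, the element
$$
 c^\gamma=\sigma_{s\gamma}(b^*)\,c\,\sigma_\gamma(b)
$$
lies in the unit ball of $M$. Moreover,
$$
 u_s^*c^\gamma=\sigma_\gamma(b^*)\,z\,\sigma_\gamma(b)=\sigma_\gamma\bigl(b^*\sigma_\gamma^{-1}(z)b\bigr),
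$$
so that $E(b^*\sigma_\gamma^{-1}(z)b)=(c^\gamma)_s\circ\gamma$. Applying \eqref{eq:xi} to $c^\gamma$ at the point $\gamma k$, we get
\begin{equation}\label{eq:step1}
 \bigl|\partial E(b^*\sigma_\gamma^{-1}(z)b)(k)\bigr|\leq\|\partial(\xi\circ\gamma)(k)\|
 \quad\text{for almost every }k.
\end{equation}

\smallskip
\emph{Step 2: passing to the limit.}
Let $h$ belong to the conull set given by Lemma~\ref{lem:approx} for $z$ and $\xi$. Let $g\in G$, and let $(\gamma_j)$ be the corresponding sequence. The functions $\partial E(b^*\sigma_{\gamma_j}^{-1}(z)b)$ converge ultraweakly in $L^\infty(G)$ to $\partial E(b^*f^{h,g}b)$. The functions $\|\partial(\xi\circ\gamma_j)\|$ converge boundedly almost everywhere to $\|\partial\xi^{h,g}\|$. Testing \eqref{eq:step1} against functions in $L^1(G)$, we obtain
$$
 |\partial E(b^*f^{h,g}b)(k)|\leq\|\partial\xi^{h,g}(k)\|\quad\text{for almost every }k.
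$$
To write this out, associate with $(g,k)$ the points and weights
$$
 y_t=\theta(gtkP),\quad y'_t=\theta(gtkwP),\qquad
 \beta_t=|b_t(kP)|^2,\quad\beta'_t=|b_t(kwP)|^2\qquad(t\in\Gamma).
$$
They do not depend on $h$. By \eqref{eq:markov}, the inequality becomes
\begin{equation}\label{eq:step2}
 \Bigl|\sum_{t\in\Gamma}\beta_tf(hy_t)-\sum_{t\in\Gamma}\beta'_tf(hy'_t)\Bigr|
 \leq\|\xi(hy_e)-\xi(hy'_e)\|.
\end{equation}
Both sides are Borel in $(h,g,k)$. By Fubini's theorem, for almost every $(g,k)$, \eqref{eq:step2} holds for almost every $h$.

Since $E(b^*b)\in L^\infty(G/P_\alpha)$, we have $\sum_t\beta_t=\sum_t\beta'_t\leq1$ for almost every $k$. Also, $\beta_{t_0}>0$ for a set of $k$ of positive measure. In view of Lemma~\ref{lem:geometry}(4), we can therefore fix one pair $(g,k)$ such that
\begin{itemize}
\item[(a)] \eqref{eq:step2} holds for almost every $h$;
\item[(b)] $\sum_t\beta_t=\sum_t\beta'_t\leq1$ and $\beta_{t_0}>0$;
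\item[(c)] the point $y:=y_{t_0}$ differs from every $y_t$ with $t\neq t_0$ and from every $y'_t$.
\end{itemize}

\smallskip
\emph{Step 3: collapsing the configuration.}
Apply Lemma~\ref{lem:geometry}(3) to $y$, obtaining $y_\infty\neq y$ and $(l_n)$. Right translations preserve null sets, so we may replace $h$ by $hl_n$ in (a). Integration gives
\begin{multline*}
 \int_G\Bigl|\sum_t\beta_tf(hl_ny_t)-\sum_t\beta'_tf(hl_ny'_t)\Bigr|\,dm(h)\\
 \leq\int_G\|\xi(hl_ny_e)-\xi(hl_ny'_e)\|\,dm(h).
\end{multline*}
We have $l_ny_{t_0}=y$, and by (c) all the other points $l_ny_t$, $l_ny'_t$ tend to $y_\infty$. Since $t_0\neq e$, this applies to both $l_ny_e$ and $l_ny'_e$. The right-hand side thus tends to $0$ by Lemma~\ref{lem:geometry}(1). By the same lemma and the summability of the weights, the function inside the absolute value converges in $L^1(G,m)$ to
$$
 \beta_{t_0}f(hy)+\Bigl(\sum_{t\neq t_0}\beta_t-\sum_t\beta'_t\Bigr)f(hy_\infty)
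 =\beta_{t_0}\bigl(f(hy)-f(hy_\infty)\bigr),
$$
where we used (b). Hence $f(hy)=f(hy_\infty)$ for almost every $h$, and Lemma~\ref{lem:geometry}(2) gives $c_s=f\in L^\infty(G/P_\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $Q$ be given by Proposition~\ref{prop:E}. Proposition~\ref{prop:key} applies to every $\alpha$ with $P_\alpha\leq Q$. By (F2), all Fourier coefficients of all elements of $M$ lie in $L^\infty(G/Q)$. Then \eqref{eq:membership} gives $M\subset L^\infty(G/Q)\rtimes\Gamma$.
\end{proof}

\section{The case of $E(M)=\C1$}

In this case Theorem~\ref{thmB} places $M$ inside $L(\Gamma)$. What remains is the invariant subalgebra rigidity property of \cite{AJ23}, which is known for many groups; see \cite{KP23,AJ23,DJ24}. We deduce it for our lattices from Zariski density, by a comparison of Fourier supports in the spirit of \cite{AJ23}.

\begin{lemma}\label{lem:identity}
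Let $H$ be a non-abelian simple group, and let $t,t'\in H\setminus\{e\}$ and $r,r'\in H$. If $r\,gtg^{-1}=gt'g^{-1}\,r'$ for all $g\in H$, then $r=r'=e$.
\end{lemma}

\begin{proof}
Let $C$ and $C'$ be the conjugacy classes of $t$ and $t'$. Then $Cr=rC=C'r'$. The normal subgroup $\{h\in H\mid Ch=C\}$ does not contain $t^{-1}$, so it is trivial. Thus $r(r')^{-1}$ is the only element $h$ with $Ch=C'$. All its conjugates have the same property, so it is central, and $r=r'$. The identity now says that every conjugate of $r$ conjugates $t$ to $t'$. The conjugacy class of $r$ therefore lies in a left coset of the centralizer of $t$, and $r=e$ by (F5).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
By Theorem~\ref{thmB}, $M\subset L(\Gamma)$. Let $\tau$ be the canonical trace. We may assume $M\neq\C1$, and choose $b\in M$ with $\tau(b)=0$ and $\|b\|_2=1$.

Let $t,t'\in\Gamma\setminus\{e\}$ and $(r,r')\in\Gamma^2\setminus\{(e,e)\}$. View $\Gamma$ inside $G_1$, using Lemma~\ref{lem:free}. By Lemma~\ref{lem:identity}, the equation $rgtg^{-1}=gt'g^{-1}r'$ defines a proper Zariski closed subset of $G_1$. By (F1), finitely many such sets cannot cover $\Gamma$. Hence there is a sequence $(\gamma_j)$ in $\Gamma$ such that, for every quadruple as above,
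$$
 r\gamma_jt\gamma_j^{-1}\neq\gamma_jt'\gamma_j^{-1}r'\quad\text{for all large }j.
$$
Put $b^{(j)}=\sigma_{\gamma_j}(b)\in M$. Approximating $b$ in $\|\cdot\|_2$ by finite sums supported on $\Gamma\setminus\{e\}$, we find
$$
 \langle u_rb^{(j)},b^{(j)}u_{r'}\rangle\to0\qquad\text{for }(r,r')\neq(e,e).
$$
For $r=r'=e$, this inner product equals $1$. Since $|\langle zb^{(j)},b^{(j)}u_{r'}\rangle|\leq\|z\|_2\|b\|$ for $z\in L(\Gamma)$, a second approximation gives
$$
 \tau\bigl(u_{r'}^*(b^{(j)})^*zb^{(j)}\bigr)=\langle zb^{(j)},b^{(j)}u_{r'}\rangle\to\tau(z)\,\delta_{r',e}.
$$
In other words, $(b^{(j)})^*zb^{(j)}\to\tau(z)1$ ultraweakly.

Take $z=u_s^*c$ with $c\in M$ and $s\in\Gamma$. As $u_s^*M$ is an ultraweakly closed $M$-bimodule, it contains the limit $c_s1$. Thus $u_s\in M$ whenever $c_s\neq0$. By \eqref{eq:membership}, $M=L(\Lambda)$ for the normal subgroup $\Lambda=\{s\in\Gamma\mid u_s\in M\}$.
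\end{proof}

\section{The case of $E(M)=L^\infty(G/Q)$}

The first step below, and the projections $p_s$, are taken from \cite[Section 3]{Zho26}, which builds on Suzuki's work \cite{Suz20}. We replace the appeal made there to \cite{AH24} by the observation that each $p_s$ is central in $M$.

\begin{proof}[Proof of Theorem~\ref{thmD}]
Put $D=L^\infty(G/Q)$. By Theorem~\ref{thmB}, $D\subset M\subset D\rtimes\Gamma$. For $s\in\Gamma$, the space $X_s=u_s^*M$ is an ultraweakly closed $M$-bimodule. So $X_s\cap D$ is an ultraweakly closed ideal of $D$, say $X_s\cap D=Dp_s$ with $p_s$ a projection. Note that $u_sp_s\in M$.

We first show that
\begin{equation}\label{eq:ps}
 c_s\in Dp_s\qquad(c\in M,\ s\in\Gamma).
\end{equation}
The ultraweakly closed convex hull of $\{vu_s^*cv^*\mid v\in\cU(D)\}$ lies in $X_s$, and $E$ is constant on it with value $c_s$. By the Markov--Kakutani theorem, it contains an element commuting with $D$. By \eqref{eq:commutant}, this element lies in $A$, so it equals $c_s$. Since also $c_s\in D$, we obtain \eqref{eq:ps}.

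Next, let $s,t\in\Gamma$ and $v=u_tp_t\in M$. Both $v^*p_sv$ and $vp_sv^*$ belong to $X_s\cap D=Dp_s$. Compressing them by $1-p_s$ gives
$$
 p_sv(1-p_s)=0,\qquad(1-p_s)vp_s=0.
$$
So $p_s$ commutes with $u_tp_t$. By \eqref{eq:ps}, it commutes with $u_tc_t$ for every $c\in M$. All Fourier coefficients of $p_sc-cp_s$ therefore vanish, and $p_s\in M'\cap A$.

The algebra $M'\cap A$ is $\Gamma$-invariant, so it equals $L^\infty(G/Q')$ for some $Q'$ by Proposition~\ref{prop:E}. If $Q'\neq G$, then \eqref{eq:commutant} gives $M\subset A$, so $M=D$ and we take $\Lambda=\{e\}$. If $Q'=G$, then each $p_s$ is $0$ or $1$. In that case, \eqref{eq:ps} shows that all elements of $M$ are supported on the normal subgroup $\Lambda=\{s\in\Gamma\mid u_s\in M\}$. By \eqref{eq:membership}, $M=D\rtimes\Lambda$.
\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Theorem~\ref{thmB} gives $E(M)=L^\infty(G/Q)$ for some $P\leq Q\leq G$. Apply Theorem~\ref{thmC} if $Q=G$, and Theorem~\ref{thmD} otherwise.
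\end{proof}

Margulis' factor theorem is well known to fail in rank one, and hence so does Theorem~\ref{thmA}. We close by showing that the case of scalar expectation fails as well.

\begin{proposition}\label{prop:rankone}
Let $\Gamma<\mathrm{PSL}_2(\R)$ be a lattice which is free of rank three, and let $A=L^\infty(\mathbb P^1(\R))$. There is a $\Gamma$-invariant von Neumann subalgebra $M\subset A\rtimes\Gamma$ with $E(M)=\C1$ and $M\not\subset L(\Gamma)$.
\end{proposition}

\begin{proof}
Write $\Gamma=\langle t\rangle*\Sigma$ with $\Sigma$ free of rank two. The kernel $N$ of the retraction $\Gamma\to\Sigma$ sending $t$ to $e$ is freely generated by $\{sts^{-1}\mid s\in\Sigma\}$. Through this retraction, $\Gamma$ acts on the Gromov boundary $X$ of $\Sigma$ with no invariant probability measure. By amenability of $\Gamma\curvearrowright\mathbb P^1(\R)$, there is a measurable $\Gamma$-map $\mathbb P^1(\R)\to\mathrm{Prob}(X)$; see \cite[\S4.3]{Zim84}. It is $N$-invariant and not essentially constant. Hence the fixed point algebra $A^N$ contains a non-scalar unitary $v$.

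Define a homomorphism $\chi:N\to\cU(A^N)$ by $\chi(sts^{-1})=\sigma_s(v)$ for $s\in\Sigma$. Then
$$
 \chi(\gamma n\gamma^{-1})=\sigma_\gamma(\chi(n))\qquad(\gamma\in\Gamma,\ n\in N).
$$
For $\gamma\in\Sigma$ this holds on the generators of $N$, and for $\gamma\in N$ both sides equal $\chi(n)$. Since $A^N$ commutes with $u_n$ for $n\in N$, the unitaries $u_n\chi(n)$ form a group, and this group is normalized by every $u_\gamma$. Let $M$ be its ultraweakly closed linear span. Then $M$ is $\Gamma$-invariant and $E(M)=\C1$, while $u_tv\in M\setminus L(\Gamma)$.
\end{proof}

\end{document}
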